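\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption (A)}
\newtheorem*{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}

\title{Optimal concentration bounds for sums of products\\ and monotone arrays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the largest possible order of the concentration function of a sum of independent random entries of monotone arrays. Let $M_1,\dots,M_k$ be real arrays on $\{1,\dots,N\}^d$ whose mixed differences of order $d$ over unit cubes are all at least one, and let $X_1,\dots,X_k$ be independent uniform indices. For
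\[
 k\ge k_d=2^{d-2}(d^2+3d+8)-4
\]
we prove
\[
 \sup_{a\in\R}\Prob\Bigl\{a\le\sum_{j=1}^kM_j(X_j)\le a+1\Bigr\}\le\frac{C}{N^d\sqrt k},
\]
where $C$ depends only on $d$. The array $x_1\cdots x_d$ attains this order. Consequently, sums of $k_d$ products of $d$ elements of an arbitrary finite set $A\subset\R$ take each value with probability $O(|A|^{-d})$, with no loss of a small power or a logarithm. For $d=2$, fourteen products suffice. We obtain the same exponent for every polynomial that has a monomial in all $d$ variables, and the sharp order $n^{-d-1/2}$ for random $d$-dimensional assignments. The proof rests on a weighted mean value estimate for the characteristic function, obtained by induction on $d$ from a splitting of the array into light and heavy cells.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\xi_{ji}$, $1\le j\le k$, $1\le i\le d$, be independent real random variables, none of which has an atom larger than $p$, and put
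\[
 S=\sum_{j=1}^k\xi_{j1}\xi_{j2}\cdots\xi_{jd}.
\]
The concentration function of a real random variable $Y$ is
\[
 Q(Y;\lambda)=\sup_{a\in\R}\Prob\{a\le Y\le a+\lambda\},\qquad\lambda\ge0,
\]
so that $Q(Y;0)$ is its largest atom. We ask how large $Q(S;0)$ can be when nothing else is known about the distributions. If all $\xi_{ji}$ are uniform on $[N]=\{1,\dots,N\}$, then $p=1/N$, and $S$ is an integer with standard deviation at most $\sqrt k\,N^d$. Hence $Q(S;0)\ge cp^d/\sqrt k$. The problem is to decide whether this example is extremal, up to a constant, once $k$ exceeds a threshold depending only on $d$. For variables uniform on a finite set $A\subset\R$, this is the problem of the optimal upper bound for the number of solutions of
\begin{equation}\label{eq:sop}
 \sum_{j=1}^ka_{j1}\cdots a_{jd}=a,\qquad a_{ji}\in A.
\end{equation}

The case $d=1$ is classical. After the work of Erd\H os~\cite{Erdos} and Rogozin~\cite{Rogozin}, Kesten~\cite{Kesten} obtained the bound $Cp/\sqrt k$ for $p\le1/2$. Fourier methods for such questions were developed by Esseen~\cite{Esseen} and Hal\'asz~\cite{Halasz}. Applied to the $k$ products, the linear theory gives only the first power of $p$, because a single product can have an atom of order $p$. The polynomial Littlewood--Offord problem concerns a different regime, in which the variables are random signs and their number grows; see Costello et al.~\cite{CTV} and Grebennikov~\cite{Grebennikov}.

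The exponent two is known for quadratic forms whose arguments are themselves sums. Bentkus and G\"otze~\cite{BG} obtained bounds of order $1/n$ for nondegenerate quadratic forms in a sum of $n$ i.i.d.\ vectors in dimension at least nine. G\"otze and Zaitsev~\cite{GZ} reduced the dimension to five. A coordinate of such a sum has concentration of order $n^{-1/2}$, so these results correspond to $p^2$. Their proofs depend on the additive structure of the arguments, which an arbitrary set $A$ does not have.

For arbitrary sets, the expected exponent is known for the number of values. Balog and Roche-Newton~\cite{BR} showed that sums of $4^{d-1}$ products of $d$ elements of a set $A$ of positive reals take at least $c_d|A|^d$ values. Bounds for the number of solutions are more delicate. Shkredov~\cite{Shkredov} estimated it for long sums of products in prime fields by iterating the point--plane incidence theorem of Rudnev~\cite{Rudnev}, which is also valid over $\R$. In estimates of this type the exponent for $d=2$ tends to two as $k$ grows, but does not reach it. For products of differences, Roche-Newton and Rudnev~\cite{RNR} proved that
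\[
 (a_1-a_2)(a_3-a_4)=(a_5-a_6)(a_7-a_8)
\]
has $O(|A|^6\log|A|)$ solutions, and the logarithm cannot be removed from this statement. The disproof of the real sum-product conjecture by Bloom et al.~\cite{BSSZ} shows that arbitrary real sets can be more structured than was expected.

A parallel line of work concerns convex sets. The squeezing argument of Ruzsa et al.~\cite{RSSS} places small differences inside large gaps. Hanson et al.~\cite{HRR} used it to obtain sharp sumset bounds under higher convexity. Energy versions, with a loss in the exponent, were proved by Bradshaw et al.~\cite{BHR} and Mudgal~\cite{Mudgal}. Recently Cushman et al.~\cite{CDW} bounded the three-fold energy of $N$ points on a strictly convex curve by $O(N^{3+\varepsilon})$. These results concern functions of one variable. For a polynomial $f(x,y)$, the theory of Elekes and R\'onyai~\cite{ER} gives a power saving for a single value of $f$ unless $f$ has a special form; see Raz et al.~\cite{RSS}.

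The same loss appears for random permutations, whose anti-concentration was studied by Berger et al.~\cite{BBDV}. Hunter et al.~\cite{HPZ} proved that $\sum_ia_ib_{\pi(i)}$ has atoms at most $n^{-5/2+o(1)}$ when the $a_i$ are distinct and the $b_i$ are distinct. They report that Do, Nguyen, Phan, Tran and Vu obtained this independently. The proof in~\cite{HPZ} relies on~\cite{RNR}, and its concluding section asks for a higher order energy estimate without logarithmic loss.

\paragraph{Contributions.}
We show that the integer example is extremal in order of magnitude. For $p<1/2$ and $k\ge k_d$,
\begin{equation}\label{eq:intro}
 Q(S;0)\le C\,\frac{p^d}{\sqrt k},
\end{equation}
where $C$ depends only on $d$. In particular, \eqref{eq:sop} has $O(|A|^{kd-d})$ solutions. To our knowledge, this is the first such bound for $d\ge2$ with the exact exponent and a fixed number of summands. It includes an energy estimate of the kind requested in~\cite{HPZ}.

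No algebraic property of multiplication enters the proof. It uses only the sign of the mixed differences of the function $x_1\cdots x_d$. We therefore state the result for arrays with this property, and for intervals as well as single points. Polynomials and random assignments are treated in Section~\ref{sec:discussion}.

\section{Main result}\label{sec:main}

Let $M$ be a real function on a product of $d$ sets. Its mixed difference at the points $x,y$ is
\[
 \Delta M(x,y)=\sum_{\omega\in\{0,1\}^d}(-1)^{d-|\omega|}M(z_\omega),
\]
where the $i$th coordinate of $z_\omega$ is $y_i$ if $\omega_i=1$ and $x_i$ otherwise. We call the $z_\omega$ the corners of the pair $(x,y)$. An \emph{array} is a function $M:[N]^d\to\R$. We write $\one=(1,\dots,1)$, and inequalities between vectors are coordinatewise.

\begin{assumption}
For a given $\lambda>0$, either $\Delta M(x,x+\one)\ge\lambda$ for all $x\in[N-1]^d$, or $\Delta M(x,x+\one)\le-\lambda$ for all $x\in[N-1]^d$.
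\end{assumption}

Mixed differences add when a box is cut into smaller boxes. Hence (A) gives $|\Delta M(x,y)|\ge\lambda$ whenever $x$ and $y$ differ in every coordinate, and (A) passes to subarrays. Put
\begin{equation}\label{eq:kd}
 k_d=2^{d-2}(d^2+3d+8)-4 .
\end{equation}
Thus $k_1=2$, $k_2=14$ and $k_3=48$.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $N\ge2$ and $k\ge k_d$. Suppose that the arrays $M_1,\dots,M_k$ on $[N]^d$ satisfy \textup{(A)} with the same $\lambda$. Let $X_1,\dots,X_k$ be independent and uniform on $[N]^d$, and put $S_k=\sum_jM_j(X_j)$. Then
\begin{equation}\label{eq:main}
 Q(S_k;\lambda)\le\frac{C}{N^d\sqrt k},
\end{equation}
where $C$ depends only on $d$.
\end{theorem}

Since $C$ is independent of $\lambda$, the bound holds for $Q(S_k;0)$ as soon as the differences $\Delta M_j(x,x+\one)$ of each array have one strict sign. The next statement contains \eqref{eq:intro}.

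\begin{corollary}\label{cor:multi}
Let $F$ be a real multilinear polynomial of degree $d$. Suppose that it has $k\ge k_d$ monomials of degree $d$ on pairwise disjoint sets of variables, with coefficients of modulus at least $c_F>0$, and that no monomial of $F$ involves variables from two of these sets. Let $\delta\ge0$, and let $\xi=(\xi_i)$ have independent real coordinates with $Q(\xi_i;\delta)\le p<1/2$. Then
\[
 Q\bigl(F(\xi);c_F\delta^d\bigr)\le C\,\frac{p^d}{\sqrt k},
\]
where $C$ depends only on $d$.
\end{corollary}

\paragraph{Energies and distances.}
Let $A,B\subset\R$ have $N\ge2$ elements each. The array $ab$ on $A\times B$ has positive mixed differences, so
\[
 \#\{a_1b_1+\dots+a_7b_7=a_8b_8+\dots+a_{14}b_{14}:\ a_j\in A,\ b_j\in B\}\le CN^{26}.
\]
Likewise, conditioning on the primed variables shows that
\[
 \Prob\Bigl\{\sum_{j=1}^{14}c_j(a_j-a_j')(b_j-b_j')=0\Bigr\}\le\frac C{N^2}
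\]
for all nonzero real $c_j$ and independent uniform $a_j,a_j'\in A$, $b_j,b_j'\in B$. This is the quantity that is bounded by $CN^{-2}\log N$ in~\cite{HPZ}.

Next, let $k\ge14$ and $1<q<\infty$. Consider the $n=N^k$ points of a product $A_1\times\dots\times A_k\subset\R^k$ with $|A_j|=N\ge2$. By strict convexity, $|x-y|^q$ has negative mixed differences. Therefore any given $\ell^q$ distance occurs for at most
\[
 C\,k^{-1/2}\,n^{2-2/k}
\]
pairs of points, with an absolute constant $C$. For $q=2$ the cube $[N]^k$ attains this order, by Chebyshev's inequality.

\section{Discussion}\label{sec:discussion}

For $d=2$, Assumption (A) says that $M$ or $-M$ is a strict Monge matrix; see Burkard et al.~\cite{BKR}. For general $d$ it says that $M$ or $-M$ is the distribution function of a measure giving mass at least $\lambda$ to each cell, up to terms that omit a variable. The masses may be of completely different sizes, and the lower order terms are arbitrary. The order in \eqref{eq:main} is best possible for all $d$, $N$ and $k$.

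\begin{proposition}\label{prop:sharp}
The array $M(x)=x_1\cdots x_d$ satisfies \textup{(A)} with $\lambda=1$. If $M_j=M$ for all $j$, then $Q(S_k;0)\ge(7N^d\sqrt k)^{-1}$.
\end{proposition}

It is not enough to assume that the mixed differences are nonzero.

\begin{proposition}\label{prop:sign}
For every prime $N$ there is an array $M$ on $[N]^d$ such that $|\Delta M(x,y)|\ge1$ whenever $x$ and $y$ differ in every coordinate, while $Q(S_k;0)\ge1/(kN)$ when all $M_j$ equal $M$.
\end{proposition}

A lower bound on the number of summands is also necessary.

\begin{proposition}\label{prop:few}
Fix $d$ and $k$. Suppose that $N^dQ(S_k;0)$ is bounded over all $N$ and all arrays satisfying \textup{(A)}. Then $k\ge d$, and $k\ge5$ if $d=2$.
\end{proposition}

The least admissible $k$ for $d=2$ thus lies between $5$ and $14$. We do not determine it, nor whether $k_d$ can be replaced by a polynomial in $d$. The sides of the array cannot be made arbitrarily unequal either: for $M(x,y)=(x-1)y$ on $[2]\times[N]$, the sum vanishes with probability $2^{-k}$ for every $N$.

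We close this section with two extensions. The first allows the mixed derivative to change sign. Only the constant, and not the number of summands, depends on the degree.

\begin{theorem}\label{thm:poly}
Let $k\ge k_d+d+1$, and let $f_1,\dots,f_k$ be real polynomials in $d$ variables of degree at most $D$, each having a monomial that involves all $d$ variables. If the $\xi_{ji}$ are independent real random variables with $Q(\xi_{ji};0)\le p$, then
\[
 Q\Bigl(\sum_{j=1}^kf_j(\xi_{j1},\dots,\xi_{jd});0\Bigr)\le Cp^d,
\]
where $C$ depends only on $d$ and $D$.
\end{theorem}

For $d=2$ this is a dichotomy of Elekes--R\'onyai type. If $f(x,y)$ is not of the form $u(x)+v(y)$, then a sum of $17$ independent values of $f$ on any product of two $N$-element sets has atoms $O(N^{-2})$. If $f=u(x)+v(y)$, one can choose the sets so that their images under $u$ and $v$ lie in $N$-term progressions with the same difference. A sum of $k$ values then has an atom of size at least $1/(2kN)$.

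The second extension replaces independent indices by random permutations.

\begin{theorem}\label{thm:perm}
Let $d\ge2$, let $M$ be an array on $[n]^d$ satisfying \textup{(A)}, and let $\pi_2,\dots,\pi_d$ be independent uniform permutations of $[n]$. Put $W=\sum_{i=1}^nM(i,\pi_2(i),\dots,\pi_d(i))$. Then
\[
 Q(W;\lambda)\le Cn^{-d-1/2},
\]
where $C$ depends only on $d$. For $M(x)=x_1\cdots x_d$ one has $Q(W;0)\ge n^{-d-1/2}/7$.
\end{theorem}

For $d=2$, Theorem~\ref{thm:perm} gives $O(n^{-5/2})$ for the cost of a random assignment in any strict Monge matrix. The matrices $(a_ib_j)$ of~\cite{HPZ} are a special case. We do not address the leading constant conjectured there.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By scaling we take $\lambda=1$. Constants $C,c>0$ depend only on $d$ unless stated otherwise. We write $e(\theta)=e^{2\pi i\theta}$, $\|\theta\|$ for the distance from $\theta$ to the nearest integer, and $|T|$ for the Lebesgue measure of a set $T$. For an array $M$ and independent uniform indices $X,X'$, put
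\[
 \varphi_M(t)=\E\,e(tM(X)),\qquad
 \rho_M(t)=\bigl(\E\|t\,\Delta M(X,X')\|^2\bigr)^{1/2}.
\]
We use Esseen's inequality~\cite{Esseen}: for every real random variable $Y$,
\begin{equation}\label{eq:esseen}
 Q(Y;1)\le C\int_{-1}^1|\E\,e(tY)|\,dt .
\end{equation}

\paragraph{Role of the two Fourier estimates.}
The function $|\varphi_M|$ can return to one at frequencies that depend on the arithmetic of $M$. As in~\cite{BG}, we symmetrize and bound the measure of the set where it is large, without locating that set. Proposition~\ref{prop:mean} gives
\begin{equation}\label{eq:mean}
 \int_{-1}^1|\varphi_M(t)|^{k_d}\,dt\le CN^{-d}
\end{equation}
under (A). This is the source of the factor $N^{-d}$ and the main part of the paper. Its proof is a Fourier version of the squeezing argument of~\cite{RSSS,HRR}. Proposition~\ref{prop:small} then describes the frequencies at which $\rho_M$ is small, and supplies the factor $k^{-1/2}$.

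\subsection{Uniform indices}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:esseen} and H\"older's inequality,
\[
 Q(S_k;1)\le C\prod_{j=1}^k\Bigl(\int_{-1}^1|\varphi_{M_j}(t)|^k\,dt\Bigr)^{1/k}.
\]
It suffices to bound each integral by $CN^{-d}k^{-1/2}$. Let $M=M_j$ and $c_0=2^{-d-4}$. Lemma~\ref{lem:damp} gives $|\varphi_M|\le\exp(-4^{1-d}\rho_M^2)$. By Proposition~\ref{prop:small}, the set $\{\rho_M\le c_0\}$ contributes at most $CN^{-d}k^{-1/2}$. On its complement,
\[
 |\varphi_M|^k\le\exp\{-4^{1-d}c_0^2(k-k_d)\}\,|\varphi_M|^{k_d}\le Ck^{-1/2}|\varphi_M|^{k_d},
\]
and \eqref{eq:mean} gives the same bound.
\end{proof}

\subsection{Arbitrary distributions}

\begin{lemma}\label{lem:mixture}
Suppose that $Q(\xi;\delta)\le p<1/2$, where $\delta\ge0$. Let $N$ be the largest integer smaller than $1/p$, so that $N\ge2$ and $N\ge1/(2p)$. Then the law of $\xi$ is a mixture of uniform distributions on $N$-point sets whose consecutive gaps exceed $\delta$.
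\end{lemma}

\begin{proof}
Let $G$ be the quantile function of $\xi$, let $V$ be uniform on $(0,1)$, and put $a_i=G((i-1+V)/N)$ for $i\in[N]$. If $I$ is uniform on $[N]$ and independent of $V$, then $a_I$ has the law of $\xi$. For each value of $V$, the law of $\xi$ gives mass at least $1/N>p$ to $[a_i,a_{i+1}]$. Hence $a_{i+1}-a_i>\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
Condition on the variables outside the $k$ given sets. Then $F$ is a constant plus $k$ multilinear polynomials, one in each set. The coefficient of the full monomial in each of them is unchanged, because $F$ has degree $d$. Condition further on the $N$-point sets of Lemma~\ref{lem:mixture}. We obtain $k$ arrays on $[N]^d$. Their differences over unit cubes equal the top coefficient times a product of $d$ gaps. If $\delta>0$, they satisfy (A) with $\lambda=c_F\delta^d$. If $\delta=0$, they satisfy (A) with some $\lambda>0$. Apply Theorem~\ref{thm:main} conditionally and average.
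\end{proof}

\section{Proofs of the statements in Section~\ref{sec:discussion}}\label{sec:other}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Clearly $\Delta M(x,x+\one)=1$. Let $Y$ be integer valued with variance at most $v^2$, where $v\ge1$. By Chebyshev's inequality, at most $4v+1\le5v$ integers carry mass at least $3/4$. Hence
\begin{equation}\label{eq:cheb}
 Q(Y;0)\ge\frac1{7v}.
\end{equation}
Take $Y=S_k$ and $v=\sqrt k\,N^d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Let $M(x)\in\{0,\dots,N-1\}$ be the residue of $x_1\cdots x_d$ modulo $N$. Then $\Delta M(x,y)\equiv\prod_i(y_i-x_i)\pmod N$. This is a nonzero residue when $x$ and $y$ differ in every coordinate. On the other hand, $S_k$ takes at most $kN$ values.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:few}]
The array $(x_1+\dots+x_d)^d/d!$ satisfies (A) with $\lambda=1$ and takes at most $dN$ values. Thus $Q(S_k;0)\ge(dN)^{-k}$, which forces $k\ge d$.

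For $d=2$ we use the classical four-square obstruction, in the form in which it is applied to the central limit theorem in~\cite[Proposition~3.2]{NSSU}. Adding an independent summand does not increase $Q$, so it suffices to exclude $k=4$. The array $M(x,y)=-(x-y)^2/2$ satisfies (A) with $\lambda=1$. Let $m=1\cdot3\cdots(2j-1)$ and $N=2\lceil\sqrt m\,\rceil\le4\sqrt m$. For uniform $(x,y)\in[N]^2$, each integer of modulus at most $\sqrt m$ equals $x-y$ with probability at least $1/(2N)$. By Jacobi's theorem, the odd number $m$ has $8\sum_{h\mid m}h$ representations as a sum of four squares. Therefore
\[
 N^2\,\Prob\{S_4=-m/2\}\ge\frac1{32m}\sum_{h\mid m}h\ge\frac1{32}\Bigl(1+\frac13+\dots+\frac1{2j-1}\Bigr),
\]
which is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
In this proof constants may depend on $d$ and $D$. We may assume $p<1/2$. By Lemma~\ref{lem:mixture}, we may also assume that each $\xi_{ji}$ is uniform on an $N$-point set, with $N\ge1/(2p)$. Each $f_j$ then defines an array on $[N]^d$. Multiply all the $f_j$ by one large constant, so that every nonzero mixed difference of these arrays has modulus at least one.

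Let $M$ be the array defined by $f=f_j$. We claim that, for $0<\eta\le1$,
\begin{equation}\label{eq:polylevel}
 |\{t\in[-1,1]:|\varphi_M(t)|\ge\eta\}|\le C\eta^{-k_d-d}N^{-d}.
\end{equation}
The polynomial $g=\partial_1\cdots\partial_df$ is nonzero. Let $C_1$ be the constant in Lemma~\ref{lem:cells}, and put $L=\lceil2(d+C_1)/\eta\rceil$. If $N<L^2$, then \eqref{eq:polylevel} is trivial, since $k_d\ge d$.

Otherwise put $N'=\lfloor N/L\rfloor\ge N/(2L)$. Cut the first $LN'$ points in each coordinate into $L$ consecutive groups of $N'$ points. This gives $L^d$ subarrays of side $N'$, and the omitted indices have probability at most $dL/N\le d/L$. Call a subarray good if $g$ has no zero on the convex hull of its points. By Lemma~\ref{lem:cells}, the other subarrays have total probability at most $C_1/L$. A mixed difference of $f$ is the integral of $g$ over the corresponding box, so each good subarray satisfies (A) with $\lambda=1$. If $|\varphi_M(t)|\ge\eta$, then
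\[
 \frac\eta2\le L^{-d}\sum_{M'\text{ good}}|\varphi_{M'}(t)|,
 \qquad\text{hence}\qquad
 \Bigl(\frac\eta2\Bigr)^{k_d}\le L^{-d}\sum_{M'\text{ good}}|\varphi_{M'}(t)|^{k_d}.
\]
Integrating and applying \eqref{eq:mean} to each $M'$ bounds the measure in \eqref{eq:polylevel} by $C\eta^{-k_d}(L/N)^d$. This proves the claim.

Integration in $\eta$ gives $\int_{-1}^1|\varphi_M|^k\,dt\le CN^{-d}$ for $k\ge k_d+d+1$. The theorem follows from \eqref{eq:esseen} and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
Take $\lambda=1$ and put $K=\lfloor n/(d+1)\rfloor$. We may assume $K\ge2$. By Lemma~\ref{lem:perm},
\[
 |\E\,e(tW)|\le\E_Y\exp\{-cK\rho_{M|_Y}(t)^2\},
\]
where $M|_Y$ is a random subarray of side $K$ whose law does not depend on $t$. It satisfies (A). By \eqref{eq:esseen} and Proposition~\ref{prop:small},
\[
 Q(W;1)\le CK^{-d-1/2}+Ce^{-cc_0^2K}\le Cn^{-d-1/2}.
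\]

For the lower bound put $T_i=i\,\pi_2(i)\cdots\pi_d(i)$. For $i\ne j$ we have $0\le\E\pi_r(i)\pi_r(j)\le\E\pi_r(i)\,\E\pi_r(j)$. By independence of the permutations, $T_i$ and $T_j$ have nonpositive covariance. Thus $W=\sum_iT_i$ has variance at most $n^{2d+1}$, and \eqref{eq:cheb} applies.
\end{proof}

\appendix

\section{The mean value estimate}\label{app:mean}

This appendix proves \eqref{eq:mean}. We work with functions on a cube, which avoids questions of divisibility. The induction needs a weight $|\widehat\sigma|^2$, where the measure $\sigma$ records the spreading already obtained at coarser scales.

All measures below are Borel measures on $\R$ of total mass at most one. We write
\[
 \widehat\sigma(t)=\int e(tz)\,\sigma(dz),\qquad
 q_w(\sigma)=\sup_{a\in\R}\sigma([a,a+w)).
\]

\begin{definition}
For $p>0$ and $m\ge1$, let $\mathcal F_d(p,m)$ be the class of Borel functions $f:[0,1)^d\to\R$ such that
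\[
 0\le\Delta f(u,v)\le m\quad\text{if }u\le v,
 \qquad
 \Delta f(u,v)\ge1\quad\text{if }v-u\ge p\one .
\]
For such $f$, put $\varphi_f(t)=\int_{[0,1)^d}e(tf(u))\,du$.
\end{definition}

By additivity and positivity, the mixed difference of $f$ over a box is at least its mixed difference over any box contained in it.

\begin{lemma}\label{lem:measures}
\textup{(i)} For every $\sigma$, we have $\int_{-1}^1|\widehat\sigma(t)|^2dt\le Cq_1(\sigma)$.

\textup{(ii)} If $\nu$ is supported in a closed interval of length $m$, and $0<w\le m$, then $q_w(\sigma*\nu)\le2q_m(\sigma)q_w(\nu)$.
\end{lemma}

\begin{proof}
The integral in (i) is at most
\[
 e^\pi\int_\R e^{-\pi t^2}|\widehat\sigma(t)|^2dt
 =e^\pi\iint e^{-\pi(z-z')^2}\sigma(dz)\,\sigma(dz')\le Cq_1(\sigma).
\]
For (ii), let $\nu$ be supported in $[b,b+m]$. We have
\[
 (\sigma*\nu)([a,a+w))=\int\nu([a-z,a-z+w))\,\sigma(dz).
\]
The integrand is at most $q_w(\nu)$. It vanishes unless $z\in[a-b-m,a-b+w)$, an interval of length at most $2m$.
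\end{proof}

For integers $\ell,L\ge1$ and $c\in[L]^\ell$, put $J_c=\prod_{i=1}^\ell[(c_i-1)/L,c_i/L)$. We write $y\wedge y'$ and $y\vee y'$ for the coordinatewise minimum and maximum. The next lemma says that a random box with a marked corner almost always contains a whole marked cell.

\begin{lemma}\label{lem:filled}
Let $H\subset[L]^\ell$, and let $y,y'$ be independent and uniform on $[0,1)^\ell$. Consider the event that $y\wedge y'\in J_c$ for some $c\in H$, but the box $[y\wedge y',y\vee y']$ contains no $J_{c''}$ with $c''\in H$. Its probability is at most $2^{\ell+1}\ell/L$.
\end{lemma}

\begin{proof}
For $c\in H$, let $\gamma(c)$ be the least integer $j\ge1$ such that $c+j\one$ belongs to $H$ or lies outside $[L]^\ell$. The sets $\{c+j\one:0\le j<\gamma(c)\}$, $c\in H$, are disjoint subsets of $[L]^\ell$. Hence $\sum_{c\in H}\gamma(c)\le L^\ell$.

Let $y\wedge y'\in J_c$ and $y\vee y'\in J_{c'}$. Each pair $(c,c')$ occurs with probability at most $2^\ell L^{-2\ell}$. Suppose that $c\in H$ and $c_i'-c_i>\gamma(c)$ for all $i$. Then $c''=c+\gamma(c)\one$ lies in $[L]^\ell$, hence in $H$, and $J_{c''}$ is contained in the box. On the event in question we therefore have $0\le c_i'-c_i\le\gamma(c)$ for some $i$. For given $c$ this leaves at most $2\ell\gamma(c)L^{\ell-1}$ choices of $c'$. There are at most $2\ell L^{2\ell-1}$ pairs in total.
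\end{proof}

\begin{proposition}\label{prop:weighted}
Let $f\in\mathcal F_d(p,m)$ and $q_m(\sigma)\le s$. Then
\begin{equation}\label{eq:weighted}
 \int_{-1}^1|\varphi_f(t)|^{k_d}\,|\widehat\sigma(t)|^2\,dt\le Cs\,p^d,
\end{equation}
where $C$ depends only on $d$.
\end{proposition}

\begin{proof}
Let $d=1$, and let $\nu$ be the image of Lebesgue measure under $f$. It is supported in a closed interval of length $m$. The preimage of $[a,a+1)$ has diameter at most $p$, so $q_1(\nu)\le p$. Since $k_1=2$, both parts of Lemma~\ref{lem:measures}, applied to $\sigma*\nu$, give \eqref{eq:weighted}.

Now let $d\ge2$, put $\ell=d-1$, and assume the result in dimension $\ell$. By \eqref{eq:kd},
\begin{equation}\label{eq:recursion}
 k_d=2k_\ell+(d+1)2^\ell+4.
\end{equation}
For $0<\eta\le1$ put $E=\{t\in[-1,1]:|\varphi_f(t)|\ge\eta\}$. We shall prove
\begin{equation}\label{eq:level}
 \int_E|\widehat\sigma(t)|^2dt\le C\eta^{1-k_d}s\,p^d .
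\end{equation}
Multiplying by $k_d\eta^{k_d-1}$ and integrating over $\eta\in(0,1]$ then gives \eqref{eq:weighted}.

\medskip\noindent\textit{Step 1. Parameters and cells.}
Put
\[
 \kappa=(\eta/3)^{2^\ell},\qquad
 L=\lceil2^{\ell+2}\ell/\kappa\rceil\le C\eta^{-2^\ell}.
\]
If $Lp\ge1$ or $36p>\eta^2$, then $p\ge c\eta^{2^\ell}$. In that case \eqref{eq:level} follows from Lemma~\ref{lem:measures}(i), because $q_1(\sigma)\le s$ and $d2^\ell\le k_d-1$.

So assume $Lp<1$ and $36p\le\eta^2$. Put $B=\lfloor\eta^2/(36p)\rfloor$ and $h=1/B$. Then
\begin{equation}\label{eq:h}
 36p\eta^{-2}\le h\le72p\eta^{-2}.
\end{equation}
Write points of the cube as $(x,y)$ with $x\in[0,1)$ and $y\in[0,1)^\ell$. Let $I_b=[(b-1)h,bh)$ for $b\in[B]$. The \emph{cells} are the $T=BL^\ell$ sets $I_b\times J_c$. The \emph{weight} of a cell is the supremum of $\Delta f(u,v)$ over $u\le v$ in that cell. All sides of a cell are longer than $p$, so every weight lies in $[1,m]$.

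\medskip\noindent\textit{Step 2. Choice of a threshold.}
List the cells in order of nondecreasing weight. Put $R=\lceil6/\eta\rceil$. For $0\le j\le R$, let $\Omega_j$ be the union of the first $\lfloor jT/R\rfloor$ cells, and put $\psi_j(t)=\int_{\Omega_j}e(tf)$. Then $\psi_0=0$, $\psi_R=\varphi_f$, and
\[
 |\psi_j-\psi_{j-1}|\le\frac1R+\frac1T\le\frac\eta6+\frac1L\le\frac\eta3 .
\]
For $t\in E$, take the least $j$ with $|\psi_j(t)|\ge\eta/3$. Then $|\psi_j(t)|\le2\eta/3$. Consequently $E$ is covered by the $R$ sets
\[
 E_j=\{t\in[-1,1]:|\psi_j(t)|\ge\eta/3,\ |\varphi_f(t)-\psi_j(t)|\ge\eta/3\},\qquad1\le j\le R.
\]
Fix $j$ with $E_j\ne\emptyset$. Call the cells in $\Omega_j$ \emph{light} and the others \emph{heavy}. Let $w\in[1,m]$ be the largest weight of a light cell. Every heavy cell has weight at least $w$. The objects constructed in the next two steps depend on $j$ but not on $t$.

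\medskip\noindent\textit{Step 3. The light cells give functions with differences at most $w$.}
We apply van der Corput differencing in the first coordinate. Choose a cell $I_b\times J_c$ uniformly at random. Given the cell, let $x,x'$ be uniform on $I_b$ and let $y$ be uniform on $J_c$, independently. For $t\in E_j$, the Cauchy--Schwarz inequality in $(b,c,y)$ gives
\[
 \frac{\eta^2}9\le|\psi_j(t)|^2\le\E\bigl[1_{\{\text{the cell is light}\}}\,e\bigl(t(f(x',y)-f(x,y))\bigr)\bigr].
\]
By \eqref{eq:h}, the event $|x-x'|<p$ has probability at most $2p/h\le\eta^2/18$. Let $\mathcal G$ be the event that the cell is light and $|x-x'|\ge p$. Define the random function
\[
 g(z)=f\Bigl(x\vee x',\frac{c-\one+z}L\Bigr)-f\Bigl(x\wedge x',\frac{c-\one+z}L\Bigr),\qquad z\in[0,1)^\ell .
\]
Averaging first over $y$, we obtain $\E[1_{\mathcal G}|\varphi_g(t)|]\ge\eta^2/18$. By Jensen's inequality,
\begin{equation}\label{eq:light}
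 \E\bigl[1_{\mathcal G}|\varphi_g(t)|^{k_\ell}\bigr]\ge(\eta^2/18)^{k_\ell},\qquad t\in E_j .
\end{equation}
For $z\le z'$, the difference $\Delta g(z,z')$ is a mixed difference of $f$ over a box inside the chosen cell. On $\mathcal G$ it lies in $[0,w]$. If also $z'-z\ge Lp\one$, all sides of that box are at least $p$. Therefore
\begin{equation}\label{eq:gclass}
 g\in\mathcal F_\ell(Lp,w)\quad\text{on }\mathcal G .
\end{equation}

\medskip\noindent\textit{Step 4. The heavy cells give measures spread at scale $w$.}
Let $t\in E_j$, and let $F(x,y)$ equal $e(tf(x,y))$ on the heavy cells and zero elsewhere. Then $|\int F|\ge\eta/3$. Use Jensen's inequality in $x$, and then the Cauchy--Schwarz inequality once in each coordinate of $y$. This gives the standard box inequality
\begin{equation}\label{eq:box}
 \kappa\le\iint\int_0^1\prod_{\omega\in\{0,1\}^\ell}\mathcal C^{|\omega|}F(x,y_\omega)\,dx\,dy\,dy' .
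\end{equation}
Here $y_\omega$ are the corners of $(y,y')$, and $\mathcal C$ denotes complex conjugation. Put
\[
 Z_{y,y'}(x)=\Delta[f(x,\cdot)](y\wedge y',y\vee y').
\]
The product in \eqref{eq:box} equals $e(\pm tZ_{y,y'}(x))$ if all the points $(x,y_\omega)$ lie in heavy cells, and vanishes otherwise. The sign depends only on $(y,y')$.

Let $P_{y,y'}$ be the union of the intervals $I_b$ with the following two properties:
\begin{enumerate}
\item[(a)] for $x\in I_b$, all the points $(x,y_\omega)$ lie in heavy cells;
\item[(b)] there is a heavy cell $I_b\times J_c$ with $J_c\subset[y\wedge y',y\vee y']$.
\end{enumerate}
The point $y\wedge y'$ is one of the corners. Apply Lemma~\ref{lem:filled} for each $b$, with $H$ the set of $c$ for which $I_b\times J_c$ is heavy. It shows that the triples $(x,y,y')$ satisfying (a) but not (b) have measure at most $2^{\ell+1}\ell/L\le\kappa/2$.

Let $\nu_{y,y'}$ be the image under $Z_{y,y'}$ of Lebesgue measure restricted to $P_{y,y'}$. Removing those triples from \eqref{eq:box} gives $\iint|\widehat\nu_{y,y'}(t)|\,dy\,dy'\ge\kappa/2$. Hence
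\begin{equation}\label{eq:heavy}
 \iint|\widehat\nu_{y,y'}(t)|^2\,dy\,dy'\ge\kappa^2/4,\qquad t\in E_j .
\end{equation}

For $x\le x'$, the increment $Z_{y,y'}(x')-Z_{y,y'}(x)$ is the mixed difference of $f$ over $[x,x']\times[y\wedge y',y\vee y']$. It lies in $[0,m]$, so $\nu_{y,y'}$ is supported in a closed interval of length $m$. If an interval $I_b\subset P_{y,y'}$ lies between $x$ and $x'$, then this box contains a heavy cell by (b), and the increment is at least $w$. Thus the preimage of $[a,a+w)$ meets at most two of the intervals forming $P_{y,y'}$, and $q_w(\nu_{y,y'})\le2h$. By Lemma~\ref{lem:measures}(ii),
\begin{equation}\label{eq:newsigma}
 q_w(\sigma*\nu_{y,y'})\le4sh .
\end{equation}

\medskip\noindent\textit{Step 5. Applying the induction hypothesis.}
Multiply \eqref{eq:light} by \eqref{eq:heavy} and by $|\widehat\sigma(t)|^2$, and integrate over $E_j$. By Tonelli's theorem,
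\[
 \int_{E_j}|\widehat\sigma|^2dt
 \le C\kappa^{-2}\eta^{-2k_\ell}\iint\E\Bigl[1_{\mathcal G}\int_{-1}^1|\varphi_g|^{k_\ell}\,
 \bigl|\widehat{\sigma*\nu_{y,y'}}\bigr|^2dt\Bigr]dy\,dy' .
\]
In view of \eqref{eq:gclass} and \eqref{eq:newsigma}, the induction hypothesis applies with $w$ in place of $m$. It bounds the innermost integral by $Csh(Lp)^\ell$. Inserting the values of $\kappa$, $h$ and $L$, we obtain
\[
 \int_{E_j}|\widehat\sigma|^2dt\le C\eta^{-2^{\ell+1}-2k_\ell-2-\ell2^\ell}s\,p^d=C\eta^{2-k_d}s\,p^d,
\]
by \eqref{eq:recursion}. Summing over the $R\le7/\eta$ values of $j$ proves \eqref{eq:level}.
\end{proof}

\begin{proposition}\label{prop:mean}
If an array $M$ on $[N]^d$ satisfies \textup{(A)} with $\lambda=1$, then \eqref{eq:mean} holds.
\end{proposition}

\begin{proof}
Replacing $M$ by $-M$ does not change $|\varphi_M|$, so assume that the differences are positive. Put $f(u)=M(\lfloor Nu_1\rfloor+1,\dots,\lfloor Nu_d\rfloor+1)$. Then $\varphi_f=\varphi_M$, and $f\in\mathcal F_d(1/N,m)$ for all large $m$. Apply Proposition~\ref{prop:weighted} with $\sigma$ the unit mass at zero and $s=1$.
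\end{proof}

\section{Frequencies with small mixed differences}\label{app:small}

The first lemma holds for all arrays, without Assumption (A).

\begin{lemma}\label{lem:damp}
For every array $M$ and all real $t,\theta$,
\begin{equation}\label{eq:rhobound}
 \rho_M(t)^2\le4^d\,\E\|t(M(X)-\theta)\|^2 .
\end{equation}
Moreover, $|\varphi_M(t)|\le\exp\{-4^{1-d}\rho_M(t)^2\}$.
\end{lemma}

\begin{proof}
The signs in a mixed difference sum to zero. Hence $\Delta M(X,X')$ is a signed sum of the $2^d$ terms $M(z_\omega)-\theta$, and each corner $z_\omega$ is uniform. Minkowski's inequality gives \eqref{eq:rhobound}. Average it over $\theta=M(X')$ and use $1-\cos2\pi u\ge8\|u\|^2$. This yields
\[
 1-|\varphi_M(t)|^2\ge8\,\E\|t(M(X)-M(X'))\|^2\ge8\cdot4^{-d}\rho_M(t)^2,
\]
and the second assertion follows.
\end{proof}

We shall use the following observation twice. For fixed $x$, the function $y\mapsto\Delta M(x,y)$ equals $M(y)$ plus terms that omit a coordinate of $y$. It therefore has the same mixed differences as $M$. Also $\Delta M(y,x)=(-1)^d\Delta M(x,y)$. The use of disjoint translates in the next proof follows Hal\'asz~\cite{Halasz}.

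\begin{proposition}\label{prop:small}
Let $N\ge2$, let $M$ satisfy \textup{(A)} with $\lambda=1$, and put $c_0=2^{-d-4}$. For every $a>0$,
\[
 \int_{-1}^11_{\{\rho_M(t)\le c_0\}}\,e^{-a\rho_M(t)^2}dt\le\frac C{N^d\sqrt a}.
\]
\end{proposition}

\begin{proof}
Write $\rho=\rho_M$. This function is continuous, even and subadditive, and $\rho(0)=0$.

If $\rho(t)\le1/8$, then the real part of $\E\,e(t\Delta M(X,X'))$ is at least $1-2\pi^2\rho(t)^2\ge1/2$. This expectation is the average over $x$ of the characteristic functions of the arrays $\Delta M(x,\cdot)$, each of which satisfies (A). Apply Jensen's inequality, and then \eqref{eq:mean} to the arrays $2\Delta M(x,\cdot)$. We obtain
\begin{equation}\label{eq:rho8}
 |\{t\in[-2,2]:\rho(t)\le1/8\}|\le CN^{-d}.
\end{equation}

With probability at least $2^{-d}$, the indices $X,X'$ differ in every coordinate, and then $|\Delta M(X,X')|\ge1$. For $|u|\ge1$ we have $\int_0^1\|tu\|^2dt\ge1/24$. Hence $\int_0^1\rho^2\,dt\ge2^{-d}/24\ge c_0^2$. By continuity, $\rho$ takes every value in $[0,c_0]$ on $[0,1]$.

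Let $0<\delta\le c_0$ and $U=\{t\in[-1,1]:\rho(t)\le\delta\}$. For each integer $0\le j\le c_0/(3\delta)$, choose $t_j\in[0,1]$ with $\rho(t_j)=3j\delta$. On $t_j+U$ we have $|\rho-3j\delta|\le\delta$. These translates are therefore disjoint and contained in the set in \eqref{eq:rho8}. There are at least $c_0/(3\delta)$ of them, so $|U|\le C\delta N^{-d}$.

Finally, $e^{-a\rho^2}=\int_\rho^\infty2a\delta e^{-a\delta^2}d\delta$. The required integral is thus at most
\[
 CN^{-d}\int_0^\infty2a\delta^2e^{-a\delta^2}d\delta\le CN^{-d}a^{-1/2}.\qedhere
\]
\end{proof}

\section{Estimates for the two extensions}\label{app:ext}

\subsection{Cells met by a hypersurface}

The following count is classical; compare Yomdin and Comte~\cite{YC}. We include the proof because our grids are not equally spaced. It uses Milnor's theorem~\cite{Milnor}: the real zero set of a polynomial of degree at most $D$ in at most $d$ variables has a number of connected components bounded in terms of $d$ and $D$.

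\begin{lemma}\label{lem:cells}
Let $g$ be a nonzero real polynomial in $d$ variables of degree at most $D$. For each coordinate, let $L$ disjoint compact intervals be given. Then $g$ has a zero in at most $C_1L^{d-1}$ of the $L^d$ products of these intervals, where $C_1$ depends only on $d$ and $D$.
\end{lemma}

\begin{proof}
In each coordinate choose $L+1$ points, one in each component of the complement of the intervals. For a generic choice, $g$ is nonzero at every vertex of the resulting grid. It suffices to count the closed cells of this grid that contain a zero.

In such a cell, take a face of least dimension containing a zero. It has positive dimension, and its relative boundary contains no zero. Hence its relative interior contains a whole component of the zero set of $g$ in the affine hull of the face. Distinct faces with the same affine hull give distinct components. There are at most $2^d(L+1)^{d-1}$ affine hulls of positive dimension, and each contains a bounded number of components. Each face belongs to at most $2^d$ cells.
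\end{proof}

\subsection{The characteristic function of a random assignment}

We use the permanent inequality of Carlen et al.~\cite{CLL}: for nonnegative functions $b_1,\dots,b_K$ on $[K]$ and a uniform permutation $\tau$ of $[K]$,
\begin{equation}\label{eq:cll}
 \E\prod_{i=1}^Kb_i(\tau(i))\le\prod_{i=1}^K\Bigl(\frac1K\sum_{x=1}^Kb_i(x)^2\Bigr)^{1/2}.
\end{equation}
For $d=2$, a bound similar to the next lemma follows from an inequality of Roos; see~\cite[Lemma~A.1]{NTV}. Random transpositions are used for the same purpose in~\cite{HPZ}.

\begin{lemma}\label{lem:perm}
Let $d\ge2$ and $K=\lfloor n/(d+1)\rfloor\ge1$. Let $M$ be any array on $[n]^d$, and define $W$ as in Theorem~\ref{thm:perm}. Let $Y=Y_1\times\dots\times Y_d$, where the $Y_r$ are independent uniform $K$-subsets of $[n]$. Identify $Y$ with $[K]^d$ by increasing enumeration. Then
\[
 |\E\,e(tW)|\le\E_Y\exp\{-cK\rho_{M|_Y}(t)^2\},\qquad t\in\R .
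\]
\end{lemma}

\begin{proof}
With one more independent uniform permutation $\pi_1$, the sum $\sum_iM(\pi_1(i),\dots,\pi_d(i))$ has the law of $W$. For $i\in[K]$ and $r\in[d]$, exchange the values of $\pi_r$ at the positions $i$ and $i+rK$ when $\omega^{(i)}_r=1$, where the $\omega^{(i)}_r$ are independent fair bits. This does not change the joint law of the permutations.

Condition on the permutations before the exchanges, and put
\[
 x^{(i)}=(\pi_r(i))_{r\le d},\qquad y^{(i)}=(\pi_r(i+rK))_{r\le d}.
\]
The sum becomes a constant plus $\sum_{i\le K}V_i(\omega^{(i)})$. Here $V_i(\omega)$ is the value of $M$ at the corner $z_\omega$ of $(x^{(i)},y^{(i)})$, plus $d$ terms that each depend on one bit only. Since $d\ge2$, the mixed difference of $V_i$ over $\{0,1\}^d$ equals $\Delta M(x^{(i)},y^{(i)})$. Regarding $V_i$ as an array of side two, we have $\rho_{V_i}(t)^2=2^{-d}\|t\Delta M(x^{(i)},y^{(i)})\|^2$. Lemma~\ref{lem:damp} gives
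\[
 |\E\,e(tW)|\le\E\prod_{i=1}^Kb_i(x^{(i)}),\qquad
 b_i(x)=\exp\{-c_1\|t\Delta M(x,y^{(i)})\|^2\},\qquad c_1=2^{2-3d}.
\]

Now condition only on the points $y^{(i)}$ and the sets $Y_r=\pi_r([K])$. The maps $i\mapsto x_r^{(i)}$ are then independent uniform bijections from $[K]$ to $Y_r$. Applying \eqref{eq:cll} successively for $r=1,\dots,d$ bounds the conditional expectation by $\prod_i(\E_{x\in Y}b_i(x)^2)^{1/2}$. Since $e^{-u}\le1-u/2$ for $0\le u\le1$,
\[
 \E_{x\in Y}b_i(x)^2\le\exp\{-c_1\E_{x\in Y}\|t\Delta M(x,y^{(i)})\|^2\}.
\]
The array $\Delta M(\cdot,y^{(i)})$ on $Y$ has the same mixed differences as $M|_Y$, up to sign. By \eqref{eq:rhobound} with $\theta=0$, the right side is at most $\exp\{-c_14^{-d}\rho_{M|_Y}(t)^2\}$. Taking square roots, multiplying over $i$ and averaging proves the lemma.
\end{proof}

\end{document}
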